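\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,hyperref}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\HH{\mathbb{H}}
\def\O{\mathcal{O}}
\def\A{\mathcal{A}}
\def\P{\mathcal{P}}
\def\dlog{\operatorname{dlog}}
\def\tr{\operatorname{tr}}
\def\Tr{\operatorname{Tr}}
\def\End{\operatorname{End}}
\def\Hom{\operatorname{Hom}}
\def\Res{\operatorname{Res}}

\begin{document}

\title{$p$-adic monodromy of differential operators and complete integrability of isomonodromy equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We attach a monodromy exponent $a_\gamma$ to any connection on a curve over $\Z/p^n$ and any \'etale cohomology class $\gamma$ of its arithmetic support. The singularities are arbitrary. We prove that $a_\gamma^p-a_\gamma$ is, modulo $p$, a period of the Liouville form on the support, and that the $a_\gamma$ are Poisson commuting first integrals of all isomonodromy equations modulo every power of $p$. Where the support is smooth and ordinary, and $p$ exceeds the rank, they form a complete system. For non-resonant operators of Kontsevich and Odesskii the $a_\gamma$ are the Floquet exponents, which are therefore algebraic modulo every power of $p$.
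\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{General description of the problem}

The equation $(x\partial_x-a)f=0$ has the solution $x^a$, and the class of $a$ modulo $\Z$ is the logarithm of its monodromy, divided by $2\pi i$. In characteristic $p$ the elements $x'=x^p$ and $y=\partial_x^p$ become central, and the module defined by this equation lives on the hyperbola
\begin{equation}\label{hyp}
x'y=a^p-a.
\end{equation}
Any differential operator gives in this way a curve $L$, its \emph{arithmetic support} \cite{K}. The curve is cut out by the $p$-determinant of the operator. Away from the singular points it is also the spectral curve of the $p$-curvature.

Kontsevich and Odesskii \cite{KO1,KO} showed that the link (\ref{hyp}) between support and monodromy survives a formal deformation. They expressed the support of
$$(x\partial_x-r_1)\cdots(x\partial_x-r_m)+tQ_1+t^2Q_2+\dots,$$
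modulo $t^N$ and a large prime, through its monodromy in characteristic zero. They also made experiments on the $p$-adic behaviour of this monodromy.

For an operator which is not infinitesimally close to an Euler operator, it is not even clear what should replace $a$ in (\ref{hyp}). Complex monodromy cannot be reduced modulo $p$, and $p$-adic solutions converge only in small discs. We show that such a replacement always exists and that it is defined modulo all powers of $p$. The loops along which it is measured lie on the arithmetic support.

\medskip

{\bf Main Theorem.} {\it Consider a family of meromorphic connections of rank $m$ on curves, over a Noetherian $\Z/p^n$-scheme $S$. Let $L_s$ be the arithmetic support, over the complement of the poles, at a geometric point $s\in S$. Every class $\gamma\in H^1_c(L_s,\Z/p^n)$ determines a function $a_\gamma$ on an \'etale neighbourhood of $s$, up to a constant in $\Z/p^n$. The construction is additive in $\gamma$, commutes with base change and with reduction of $n$, and has the following properties.
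\begin{enumerate}
\item Modulo $p$ we have $\ a_\gamma^p-a_\gamma=\oint_\gamma y\,dx'$.
\item The function $a_\gamma$ is a first integral of every isomonodromic deformation, continuous or discrete.
\item The functions $a_\gamma$ Poisson commute. Suppose that $p>m$ and that the compactified support is a smooth ordinary curve of genus $g$. Then the phase space has dimension $2g$ at this point, and $g$ of the functions $a_\gamma$ have independent differentials modulo $p$ along it.
\item For the deformations of Euler operators above, with $r_i-r_j\notin\F_p$ modulo $p$ for $i\neq j$, the functions $a_\gamma$ are the usual monodromy exponents.
\end{enumerate}}

The phase space here is the symplectic leaf of the moduli space of connections. By parts 2 and 3, isomonodromy equations are completely integrable over $\Z_p$, on a pro-\'etale cover of the ordinary locus.

\subsection{Motivation and more detailed description}

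Over the complex numbers the first integrals of an isomonodromy equation are the monodromy data, and these are transcendental. For example, the first Painlev\'e equation has no algebraic first integral \cite{U}. Modulo $p$ the situation changes. The characteristic polynomial of the $p$-curvature is an algebraic map to the Hitchin base \cite{LP,BB,CZ}, and its coefficients are first integrals. Explicit polynomial integrals of Painlev\'e equations in characteristic $p$ were found by Joshi, Lasic Latimer and Roffelsen \cite{JR,JLR}. The $p$-curvature of the isomonodromy foliation itself was studied by Lam and Litt \cite{LL}.

These integrals exist in characteristic $p$, and we know of no earlier construction that lifts them modulo $p^2$ with non-zero differential. There is no formal reason for such a lift to exist, even on an \'etale cover (see Remark 4.1). Our theorem provides lifts to all orders, after replacing the coefficients of the spectral curve by Artin--Schreier roots of its periods.

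The abelian model is Dwork's unit root theory \cite{Katz}. On the ordinary locus, half of the horizontal sections of the Gauss--Manin connection on $H^1$ of a curve are $p$-adic analytic on a pro-\'etale cover. They come from $H^1$ with coefficients in $\Z_p$. For the connection $d+\omega$ of rank one, $a_\gamma$ is the pairing of $\omega$ with such a section. The Main Theorem is the corresponding statement for non-abelian cohomology, with the spectral curve of the $p$-curvature in place of the base curve.

The construction has two steps. First, wherever the support falls apart in the \'etale topology, the connection splits, and it does so modulo $p^n$. This is an integral form of the decomposition theorem of Dwork and Robba \cite{DR}; see \cite{SV,Dodd} for related uses of the support modulo $p^n$. Second, the determinants of the summands can be paired with $\gamma$, in the manner of Witt's residue symbol \cite{W}. All the obstructions vanish for one reason: a proper curve in characteristic $p$ has $p$-cohomological dimension at most one.

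The Hamiltonian flows of the $a_\gamma$ twist the connection by rank one local systems on its support. They are $p$-adic analogs of Goldman's twist flows \cite{G}. Modulo $p$ they are part of the known action of the Jacobian of the spectral curve \cite{BB,CZ}.

We do not settle the conjecture of \cite{K} that constant arithmetic support characterizes operators of geometric origin, which is the motivation of \cite{KO}. When the $p$-curvature is nilpotent, the $a_\gamma$ see only the determinant of the connection. We also do not treat $q$-difference operators.

\subsection{Content of the paper}

In Section 2 we construct the exponents $a_\gamma$.

In Section 3 we prove part 1 of the Main Theorem, and show that this formula locally determines an ordinary support.

In Section 4 we prove part 2.

In Section 5 we prove part 3. We also describe the deformation space of an ordinary connection as a torsor under a formal torus, and show that ordinary connections exist.

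In Section 6 we prove part 4, deduce that Floquet exponents are algebraic modulo $p^n$, and work out the first Painlev\'e equation.

\subsection{Notations}

We write $\Lambda=\Z/p^n$. By $k$ we denote an algebraically closed field of characteristic $p$, and by $W$ its ring of Witt vectors. All sheaves are \'etale sheaves. A subscript $0$ means reduction modulo $p$, and a prime means the Frobenius twist over the base.

A \emph{family of connections} consists of the following data:
\begin{itemize}
\item a Noetherian $\Lambda$-scheme $S$ and a smooth projective family $\pi:X\to S$ of geometrically connected curves;
\item a relative effective Cartier divisor $D$, possibly empty, with complement $j:U\to X$;
\item a vector bundle $E$ of rank $m$ on $U$ with a connection $\nabla$ relative to $S$.
\end{itemize}
We put $\Omega=\Omega^1_{X/S}$. The trace isomorphism $\Tr:R^1\pi_*\Omega\to\O_S$ is normalized so that the $\dlog$ class of a line bundle goes to its degree. It commutes with base change and kills the image of $d:R^1\pi_*\O_X\to R^1\pi_*\Omega$.

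In a local coordinate $x$ we write $\nabla_x$ for $\nabla_{\partial_x}$. The $p$-curvature $\psi=\nabla_x^p$ is a horizontal endomorphism of $E_0$. The coefficients of $\chi(y)=\det(y-\psi)$ are functions on $U_0'$ \cite[Prop.~3.2]{LP}. The \emph{support} of $E$ is the curve
$$L=\{\chi=0\}\subset T^*U_0'.$$
The projection $\varpi:L\to U'_0$ is finite and flat of degree $m$. We write $\alpha=y\,dx'$ for the Liouville form. The \'etale sites of $U$, $U_0$ and $U_0'$ are identified, as are those of $X$, $X_0$ and $X_0'$.

\section{Monodromy exponents modulo $p^n$}

For an \'etale map $V\to U$ let $L_V$ be the part of $L$ over $V$.

{\bf Lemma 2.1.} {\it
(a) If two connections $E_1,E_2$ on $V$ have disjoint supports, then
$$\nabla:\Hom(E_1,E_2)\to\Hom(E_1,E_2)\otimes\Omega$$
is an isomorphism of sheaves.

(b) Let $L_V=\bigsqcup_c L_c$ be a finite decomposition into open and closed subschemes. There is a unique $\nabla$-stable decomposition $E|_V=\bigoplus_cE_c$ in which $E_c$ has support $L_c$.}

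{\bf Proof.} We work on affine open sets with a coordinate $x$.

(a) The $p$-curvature of $H=\Hom(E_1,E_2)$ is $\phi\mapsto\psi_2\phi-\phi\psi_1$. Its eigenvalues at any point are differences of eigenvalues of $\psi_2$ and $\psi_1$, so it is invertible. Hence $\nabla_x^p$, and therefore $\nabla_x$, is bijective on $H_0\otimes_{\O_S}I$ for every $\O_{S_0}$-module $I$. Take $I=p^i\O_S/p^{i+1}\O_S$. Since $H$ is flat over $S$, these modules are the graded pieces of the $p$-adic filtration of $H$. This proves (a).

(b) Given two such decompositions, the projection $E_c\to\tilde E_{c'}$ is horizontal. By (a) it vanishes for $c\ne c'$. This gives uniqueness, so existence is a local question.

The idempotent of $L_c$ is a polynomial in $y$ with coefficients in $\O_{V_0'}$. Substituting $y=\psi$ gives the decomposition modulo $p$. Lift it to a decomposition of the bundle $E|_V$, and suppose that the off-diagonal part $b$ of $\nabla_x$ is divisible by $p^i$, $i\geq1$. Move the summands by $1+\phi$, where $\phi$ is off-diagonal and divisible by $p^i$. This changes $b$ by $\nabla_x\phi$ modulo $p^{i+1}$. By the proof of (a) we can choose $\phi$ so that $b$ becomes divisible by $p^{i+1}$. After finitely many steps $b=0$. $\square$

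We shall use the following standard fact many times.

{\bf Lemma 2.2.} {\it If a sheaf $\mathcal F$ on $X$ is killed by a power of $p$, then $R^i\pi_*\mathcal F=0$ for $i\geq2$.}

{\bf Proof.} By proper base change \cite[XII, 5.1]{SGA} the stalks are cohomology groups of the geometric fibres. A proper curve over an algebraically closed field of characteristic $p$ has $p$-cohomological dimension at most one \cite[X, \S5]{SGA}. $\square$

Consider the sheaf
$$\P=\Omega/\dlog\O_X^\times$$
on $X$. It is killed by $p^n$. A line bundle $N$ with connection defines a section $[N]$ of $\P$, namely the class of $\nabla e/e$ for a local generator $e$. We write $\O_S/\Lambda$ for the quotient of $\O_S$ by the image of the constant sheaf $\Lambda$.

{\bf Lemma 2.3.} {\it The trace induces an isomorphism $R^1\pi_*\P\cong\O_S/\Lambda$.}

{\bf Proof.} We may assume that $S$ is the spectrum of a strictly henselian local ring $(R,\mathfrak m)$. By Lemma 2.2 the map
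$$R=H^1(X,\Omega)\to H^1(X,\P)$$
is surjective. Its kernel is the image of $H^1(X,\dlog\O^\times)$. This image contains the image of $\Lambda$, because $X$ has a section and hence a line bundle of degree one.

Conversely, let $c\in R$ be the trace of a class in $H^1(X,\dlog\O^\times)$. We must show that $c$ comes from $\Lambda$. As $\Lambda$ is finite, it is enough to check this in all the rings $R/\mathfrak m^N$. We may also make a faithfully flat extension. So assume that $R$ is Artinian with algebraically closed residue field. Then $H^2(X,\O^\times)=0$, by Tsen's theorem on the closed fibre and the vanishing of coherent $H^2$.

Let $B\subset\O^\times$ be the sheaf of $p^n$-th powers and let $K\supset B$ be the kernel of $\dlog$. The kernel of the power map $\O^\times\to B$ and the quotient $K/B$ are killed by $p^n$. By Lemma 2.2 the maps
$$H^2(X,\O^\times)\to H^2(X,B)\to H^2(X,K)$$
are surjective. So $H^2(X,K)=0$, and $H^1(X,\O^\times)\to H^1(X,\dlog\O^\times)$ is surjective. Thus $c$ is the degree of a line bundle. $\square$

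Now let $\A=\varpi_*\Lambda$, regarded as a sheaf on $U$. A section of $\A$ over $V$ is a locally constant function $f:L_V\to\Lambda$. Apply Lemma 2.1 to its level sets $L_c=f^{-1}(c)$, and let $e_c$ be the projector onto $E_c$. Put
\begin{equation}\label{tau}
\iota(f)=\sum_{c\in\Lambda}c\,e_c,\qquad \tau(f)=\sum_{c\in\Lambda}c\,[\det E_c].
\end{equation}
Passing to common refinements shows that both maps are additive. The first takes values in the horizontal endomorphisms of $E$. The second is a map $\A\to\P|_U$, and so it gives a map $j_!\A\to\P$ on $X$.

{\bf Definition 2.1.} The \emph{monodromy map} of $(E,\nabla)$ is the induced homomorphism
\begin{equation}\label{defa}
R^1\pi_*\,j_!\A\longrightarrow R^1\pi_*\P=\O_S/\Lambda,\qquad\gamma\mapsto a_\gamma .
\end{equation}

By proper base change, the stalk of the left-hand side at a geometric point $s$ is $H^1_c(L_s,\Lambda)$. So every class $\gamma$ on the single curve $L_s$ defines a function $a_\gamma$ on an \'etale neighbourhood of $s$, up to a constant in $\Lambda$.

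The uniqueness in Lemma 2.1 shows that (\ref{defa}) commutes with base change and with reduction of $n$. Suppose that the family is defined over a $p$-adic formal scheme, flat over $\Z_p$. Then a class $\gamma\in H^1_c(L_s,\Z_p)$ gives an element
$$a_\gamma\in\widehat\O_s/\Z_p,$$
where $\widehat\O_s$ is the inverse limit of the strictly henselian local rings at $s$ modulo $p^n$. By Lemma 2.2 we have $H^2_c(L_s,\F_p)=0$, so every class with coefficients in $\F_p$ lifts to $\Z_p$.

\section{Explicit formula for the arithmetic support}

In this section $n=1$. For $f\in\A$ we have the form $\Tr_\varpi(f\alpha)$ on $U'$, where $\Tr_\varpi$ is the trace of the finite flat map $\varpi$. This gives a map $j_!\A\to\Omega_{X'/S}$. Apply $R^1\pi_*$ and the trace, and denote the image of $\gamma$ by
$$\oint_\gamma\alpha\ \in\O_S .$$
This \emph{period} depends only on the curve $L$, and not on the connection.

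{\bf Theorem 3.1.} {\it For every family of connections in characteristic $p$ and every $\gamma$ we have}
\begin{equation}\label{AS}
a_\gamma^p-a_\gamma=\oint_\gamma\alpha .
\end{equation}

{\bf Proof.} By Jacobson's formula, the $p$-curvature of $d+\omega$, for $\omega=u\,dx$, is
$$\kappa(\omega)=(u^p+\partial_x^{p-1}u)\,dx'=\omega^{(p)}-C\omega .$$
Here $\omega^{(p)}$ is the pullback of $\omega$ to $X'$ and $C$ is the Cartier operator. The map $\kappa$ kills logarithmic forms, so it is defined on $\P$. The $p$-curvature of $\det E_c$ is $\tr(\psi|E_c)$. This equals the trace of $y$ on $L_c$, since $L_c$ is defined by the characteristic polynomial of $\psi|E_c$. Therefore
$$\kappa(\tau(f))=\Tr_\varpi(f\alpha).$$

It remains to compute the map induced by $\kappa$ on $R^1\pi_*\Omega=\O_S$. The map $\omega\mapsto\omega^{(p)}$ is $p$-linear over $\O_S$, and $C$ is linear. Both send the $\dlog$ class of a line bundle of degree one to the class of its Frobenius twist, which also has degree one. So $\kappa$ induces $a\mapsto a^p-a$. $\square$

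We now describe when the periods determine the curve. Let $X$ be a curve of genus $g_X$ over $k$ and let $d=\deg D$. Assume from now on, whenever ordinary curves are discussed, that
$$2g_X-2+d>0,\qquad p>m .$$
A \emph{spectral curve} is a curve $\bar L$ in the total space of $\Omega_{X'}(D')$ given by an equation
$$\chi=y^m+c_1y^{m-1}+\dots+c_m=0,\qquad c_i\in H^0\big(X',\Omega_{X'}(D')^{\otimes i}\big).$$
We have $\varpi_*\O_{\bar L}=\bigoplus_{i=0}^{m-1}\Omega_{X'}(D')^{-i}$. Hence $\bar L$ is connected, and its arithmetic genus $g$ satisfies
\begin{equation}\label{genus}
2g-2=m^2(2g_X-2)+m(m-1)d .
\end{equation}

Suppose that $E$ is a bundle on $X$ and $\nabla:E\to E\otimes\Omega(D)$. For a vector field $w$ vanishing on $D$, the operator $\nabla_w^p-\nabla_{w^p}$ is regular on $D$. So the support $L$ extends to a spectral curve $\bar L$.

{\bf Definition 3.1.} The curve $\bar L$ is \emph{ordinary} if it is smooth and the natural injection $H^1(\bar L,\F_p)\otimes k\to H^1(\bar L,\O)$ is bijective. The connection is \emph{ordinary} if $\bar L$ is.

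This is an open condition. Since $p>m$, the map $\varpi$ is generically \'etale on a smooth $\bar L$. The map $H^1_c(L,\F_p)\to H^1(\bar L,\F_p)$ is surjective. For an ordinary curve we fix classes
$$\gamma_1,\dots,\gamma_g\in H^1_c(L,\Z_p)$$
whose images form a basis of $H^1(\bar L,\F_p)$.

{\bf Theorem 3.2.} {\it Let $\bar L$ be ordinary. Let $\mathcal B$ be the affine space of spectral curves which agree with $\bar L$ over $D'$. Then $\dim\mathcal B=g$, and the periods $\oint_{\gamma_i}\alpha$ are \'etale coordinates on $\mathcal B$ at $\bar L$.}

{\bf Proof.} A tangent vector to $\mathcal B$ is a variation $\delta\chi$ with $\delta c_i\in H^0(\Omega_{X'}^{\otimes i}((i-1)D'))$. By adjunction, the Poincar\'e residue
$$\nu=\frac{\delta\chi}{\partial_y\chi}\,dx'$$
identifies the space of these variations with $H^0(\bar L,\Omega_{\bar L})$. A simple root of $\chi$ varies by $-\delta\chi/\partial_y\chi$. So $\Tr_\varpi(f\alpha)$ varies by $-\Tr_\varpi(f\nu)$, at the generic point and hence everywhere. Thus the variation of $\oint_\gamma\alpha$ is, up to sign, the Serre pairing of $\nu$ with the image of $\gamma$ in $H^1(\bar L,\O)$. The images of the $\gamma_i$ form a basis of this space. $\square$

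So an ordinary support is locally determined by its part over $D'$ and the $g$ numbers $a_{\gamma_i}^p-a_{\gamma_i}$. This is the general form of (\ref{hyp}).

\section{Relation with isomonodromic deformations}

We return to arbitrary $n$. Let $\xi$ be a derivation of $\O_S$. A \emph{lift} of $\xi$ is a local derivation $v$ of $\O_X$ which restricts to $\xi$ on $\O_S$. Lifts form a torsor under the vertical vector fields.

We say that $(E,\nabla)$ is \emph{isomonodromic along} $\xi$ if to each local lift $v$ on $U$ there is assigned an additive operator $\nabla_v$ on $E$, compatibly with restriction, such that
$$\nabla_v(ue)=v(u)e+u\nabla_ve,\qquad\nabla_{v+w}=\nabla_v+\nabla_w,\qquad[\nabla_v,\nabla_w]=\nabla_{[v,w]}$$
for all functions $u$ and all vertical $w$. On the projective line, with $\nabla=d-A\,dx$ and $\nabla_\xi=\xi-B$, this is the Lax equation
\begin{equation}\label{lax}
\xi(A)-\partial_xB+[A,B]=0 .
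\end{equation}
No condition is imposed at the poles. So the definition covers the Painlev\'e, Schlesinger and Jimbo--Miwa--Ueno equations \cite{JM}, and the non-abelian Gauss--Manin connection of a family of curves \cite{Si}.

{\bf Theorem 4.1.} {\it If $(E,\nabla)$ is isomonodromic along $\xi$, then $\xi(a_\gamma)=0$ for all $\gamma$.}

{\bf Proof.} We first describe the action of $\xi$ on $R^1\pi_*\Omega$. Let $\mathcal W$ be the sheaf on $X$ of pairs $(\omega,h)$, where $\omega\in\Omega$ and $h$ is a function on lifts of $\xi$, with values in $\O_X$, such that $h(v+w)=h(v)+\omega(w)$. There is an exact sequence
$$0\to\O_X\to\mathcal W\to\Omega\to0 .$$
Define $b:\mathcal W\to\Omega$ by
$$b(\omega,h)=\mathrm{Lie}_v\,\omega-d\,h(v).$$
This does not depend on $v$, because $\mathrm{Lie}_w\,\omega=d(\omega(w))$ for vertical $w$. On the subsheaf $\O_X$ the map $b$ equals $-d$, and for $c\in\O_S$ we have
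$$b(c\omega,ch)=c\,b(\omega,h)+\xi(c)\,\omega .$$

The map $R^1\pi_*\mathcal W\to R^1\pi_*\Omega$ is surjective. Its kernel comes from $R^1\pi_*\O_X$ and is therefore killed by $b$. So $b$ induces an operator $\partial$ on $R^1\pi_*\Omega=\O_S$, and $\partial(c)=\xi(c)+c\,\partial(1)$.

Let $\mathcal Z=\ker b$. For a unit $u$ the pair
$$\mathrm{Dlog}\,u=\big(du/u,\ v\mapsto v(u)/u\big)$$
lies in $\mathcal Z$. So the class of a line bundle of degree one comes from $R^1\pi_*\mathcal Z$. This gives $\partial(1)=0$, that is, $\partial=\xi$. We have proved:
\begin{equation}\label{hor}
\text{the image of }R^1\pi_*\mathcal Z\text{ in }\O_S\text{ is killed by }\xi .
\end{equation}

Now consider a decomposition $E|_V=\bigoplus E_c$ from Lemma 2.1. Choose a coordinate $x$ and the lift $v$ with $v(x)=0$. Then $\nabla_v$ commutes with $\nabla_x$. The off-diagonal blocks of $\nabla_v$ are $\O$-linear and horizontal, so they vanish by Lemma 2.1(a). Thus each $E_c$ is isomonodromic along $\xi$, and so is $\det E_c$.

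For a local generator $e$ of $\det E_c$, the commutation relation says exactly that the pair $(\nabla e/e,\ v\mapsto\nabla_ve/e)$ lies in $\mathcal Z$. A change of $e$ adds a section of $\mathrm{Dlog}\,\O^\times$. Hence $\tau$ lifts to a map
$$j_!\A\to\mathcal Z/\mathrm{Dlog}\,\O^\times .$$
The sheaf $\mathrm{Dlog}\,\O^\times$ is killed by $p^n$. By Lemma 2.2, the image of $\gamma$ under this map locally comes from $R^1\pi_*\mathcal Z$. So a representative of $a_\gamma$ lies in the image considered in (\ref{hor}). $\square$

Discrete isomonodromic deformations, such as Schlesinger transformations, are isomorphisms of connections on $U$. They preserve $L$ and $\tau$, and hence all the $a_\gamma$. This completes the proof of part 2 of the Main Theorem.

{\bf Remark 4.1.} First integrals of a general vector field do not lift. The field $\xi=\partial_t+p\,t^{p-1}z\partial_z$ has the first integral $z$ modulo $p$. Suppose that $\xi(F)=0$ modulo $p^2$ on some \'etale open set. Then $F=G(T,z)+pF_1$ with $T=t^p$, and the coefficient of $t^{p-1}$ in $\xi(F)/p$ gives $(\partial_T+z\partial_z)G=0$ modulo $p$. The $p$-th power of $\partial_T+z\partial_z$ is $z\partial_z$. So $dF=0$ modulo $p$.

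\section{Complete integrability}

In this section $E$ is a bundle on $X$ and $\nabla:E\to E\otimes\Omega(D)$. Consider the complexes
$$\mathcal C=\big[\End E\to\End E\otimes\Omega(D)\big],\qquad\mathcal C^\vee=\big[\End E(-D)\to\End E\otimes\Omega\big]$$
in degrees $0$ and $1$, with differential $\nabla$. First order deformations of $(E,\nabla)$, with $X$ and $D$ fixed, are classified by $\HH^1(\mathcal C)$. The matrix trace gives a pairing
$$\HH^1(\mathcal C^\vee)\otimes\HH^1(\mathcal C)\to\HH^2([\O\to\Omega])=\O_S,$$
which is perfect over a field. The inclusion $\mathcal C^\vee\subset\mathcal C$ induces a skew map
$$\Theta:\HH^1(\mathcal C^\vee)\to\HH^1(\mathcal C).$$
This is the usual Poisson bivector on the moduli space (see \cite{Ma} for Higgs bundles and \cite{Bo} for connections). Its image is the tangent space to the symplectic leaf, which is the phase space of the isomonodromy equations.

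The map $\iota$ from (\ref{tau}) sends $j_!\A$ to the sheaf $\mathcal H^0(\mathcal C^\vee)$. So each $\gamma$ gives classes
$$\beta_\gamma\in\HH^1(\mathcal C^\vee),\qquad X_\gamma=\Theta(\beta_\gamma)\in\HH^1(\mathcal C).$$

{\bf Theorem 5.1.} {\it The differential of $a_\gamma$ is $\beta_\gamma$, up to a sign depending only on conventions. For all $\gamma,\tilde\gamma$ we have $\{a_\gamma,a_{\tilde\gamma}\}=0$.}

{\bf Proof.} We work over a strictly henselian base. Let $\delta\in\HH^1(\mathcal C)$. Locally on $X$ the corresponding deformation is $\nabla+\varepsilon A$ on $E[\varepsilon]$, where $\varepsilon^2=0$. The form $A$ is defined up to forms $\nabla\phi$. So it gives a global section $\bar\delta$ of the sheaf $\mathcal H^1(\mathcal C)$.

Let $f$ be a local section of $\A$. By Lemma 2.1(a) we can choose $A$ to be block diagonal for the decomposition attached to $f$. Then $E_c[\varepsilon]$ are the summands of the deformed connection, and $\tau(f)$ changes by $\varepsilon\tr(\iota(f)A)$. We also have $\tr(\iota(f)\nabla\phi)=d\tr(\iota(f)\phi)$. Hence the variation of $\tau$ is the map
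\begin{equation}\label{var}
j_!\A\to\Omega/d\O,\qquad f\mapsto\tr(\iota(f)\bar\delta),
\end{equation}
followed by multiplication by $\varepsilon$.

Apply Lemma 2.2 to the sheaves $d\O$ and $\ker d$. It shows that the natural maps
$$H^1(X,\Omega)\to\HH^2([\O\to\Omega])\to H^1(X,\Omega/d\O)$$
are isomorphisms. So the variation of $a_\gamma$ is the image of $\gamma$ under (\ref{var}). On the other hand, $\beta_\gamma$ comes from $H^1(X,j_!\A)$. The composite of the trace pairing on $j_!\A\otimes\mathcal C$ with the projection to $(\Omega/d\O)[-1]$ factors through $j_!\A\otimes\mathcal H^1(\mathcal C)[-1]$. Therefore the same image is $\pm\langle\beta_\gamma,\delta\rangle$. This proves the first assertion.

The class $X_{\tilde\gamma}$ comes from $H^1(X,\mathcal H^0(\mathcal C))$. So for $\delta=X_{\tilde\gamma}$ we have $\bar\delta=0$, and the map (\ref{var}) vanishes. Thus $\langle\beta_\gamma,X_{\tilde\gamma}\rangle=0$. $\square$

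{\bf Theorem 5.2.} {\it Let $(E,\nabla)$ be an ordinary connection over $k$. Then the image of $\Theta$ has dimension $2g$, and $X_{\gamma_1},\dots,X_{\gamma_g}$ form a basis of a Lagrangian subspace in it.}

{\bf Proof.} Regard $\mathcal H^0(\mathcal C)$ as a sheaf of algebras on $X'$. It is coherent and torsion free, and $y\mapsto\psi$ defines a homomorphism
\begin{equation}\label{end}
\varpi_*\O_{\bar L}\to\mathcal H^0(\mathcal C).
\end{equation}
At the generic point $\psi$ has distinct eigenvalues. A horizontal endomorphism commutes with $\psi$, so it is a polynomial in $\psi$ of degree less than $m$, and its coefficients must be horizontal. Hence (\ref{end}) is an isomorphism at the generic point. Since $\bar L$ is normal, it is an isomorphism everywhere.

Under (\ref{end}), the map $\iota$ is the inclusion of locally constant functions. So $X_\gamma$ is the image of $\gamma$ under
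$$H^1_c(L,\F_p)\to H^1(\bar L,\F_p)\to H^1(\bar L,\O)\to\HH^1(\mathcal C).$$
The last arrow is the edge map $H^1(\mathcal H^0(\mathcal C))\to\HH^1(\mathcal C)$, which is injective. As $\bar L$ is ordinary, the $X_{\gamma_i}$ are linearly independent. By Theorem 5.1 they span an isotropic subspace of the symplectic space $\operatorname{im}\Theta$. So $\dim\operatorname{im}\Theta\geq2g$.

For the opposite inequality, note that $\HH^0(\mathcal C)=k$ by (\ref{end}). If $D$ is empty, Riemann--Roch and duality give $\dim\HH^1(\mathcal C)=m^2(2g_X-2)+2$, which is $2g$ by (\ref{genus}). If $D$ is not empty, then $\HH^0(\mathcal C^\vee)=0$ and $\HH^2(\mathcal C^\vee)=k$, so
$$\dim\HH^1(\mathcal C^\vee)=m^2(2g_X-2+d)+1 .$$
The kernel of $\Theta$ is $\HH^0(\mathcal C/\mathcal C^\vee)/k$. The space $\HH^0(\mathcal C/\mathcal C^\vee)$ is the centralizer of the polar part of $\nabla$ in $\End E|_D$. Its dimension is at least $md$, which is the value for a general matrix over $\O_D$. Hence
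$$\dim\operatorname{im}\Theta\leq m^2(2g_X-2+d)+2-md=2g .\qquad\square$$

Theorems 5.1 and 5.2 prove part 3 of the Main Theorem. The germs $a_\gamma$ continue over the whole ordinary locus in the following sense.

{\bf Corollary 5.1.} {\it Let $S$ be flat over $\Lambda$. Suppose that all connections of the family are ordinary, and that the number of geometric points of $\bar L_s$ over $D_s'$ is constant. Then all the $a_\gamma$ become regular functions on one finite \'etale cover of $S$.}

{\bf Proof.} For a smooth proper family of ordinary curves, $R^1$ of the sheaf $\Lambda$ is locally constant. The boundary $\bar L\setminus L$ is finite and flat over $S_0$, with a constant number of geometric points in the fibres. So the direct image of $\Lambda$ from the boundary is locally constant as well. By the long exact sequence, $R^1\pi_*j_!\A$ is a finite locally constant sheaf. Pull back the extension $0\to\Lambda\to\O_S\to\O_S/\Lambda\to0$ along (\ref{defa}). The result is again finite and locally constant, and it becomes constant on a finite \'etale cover. $\square$

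The flows of the $a_\gamma$ can be integrated explicitly. We state the result for connections without poles. It is an analog of Serre--Tate theory.

{\bf Theorem 5.3.} {\it Let $X$ be a smooth projective curve of genus at least two over $W$. Let $\mathrm{Def}$ be the formal deformation space over $W$ of an ordinary connection of degree zero on $X_k$. Choose representatives of the $a_{\gamma_i}$ and subtract their constant terms. Then the map
$$a=(a_{\gamma_1},\dots,a_{\gamma_g}):\mathrm{Def}\to\widehat{\mathbb A}^g_W$$
is a torsor under the formal torus $T=H^1(\bar L,\Z_p)\otimes\widehat{\mathbb G}_m$.}

{\bf Proof.} The connection has only scalar endomorphisms, so $\mathrm{Def}$ is pro-representable. The trace $\HH^2(\mathcal C)\to\HH^2([\O\to\Omega])$ is an isomorphism, being dual to the inclusion of the scalars. It sends the obstruction to lifting a deformation to the obstruction for its determinant. The latter vanishes in degree zero. So $\mathrm{Def}$ is formally smooth of relative dimension $2g$. The map $a$ is formally smooth by Theorems 5.1 and 5.2.

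Let $(R,\mathfrak m)$ be an Artin local $W$-algebra with residue field $k$, and let $E$ be a deformation over $R$. The group $1+\mathfrak m$ is killed by a power of $p$, so $T(R)=H^1(\bar L,1+\mathfrak m)$. By Lemma 2.1, a locally constant function $u$ on the support with values in $1+\mathfrak m$ defines a horizontal automorphism of $E$. It acts by the scalar $c$ on the summand with support $u^{-1}(c)$. Regluing $E$ by a cocycle of such automorphisms defines an action of $T$ on $\mathrm{Def}$.

The regluing does not change $\tau$, so the action preserves $a$. Its derivative sends $\gamma$ to $X_\gamma$. By Theorem 5.2 this identifies $\mathrm{Lie}\,T$ with $\ker da$. So the map $T\times\mathrm{Def}\to\mathrm{Def}\times_{\widehat{\mathbb A}^g}\mathrm{Def}$ between formally smooth schemes is an isomorphism on tangent spaces, and hence an isomorphism. $\square$

In particular, two deformations with the same exponents are \'etale locally isomorphic. Finally, we check that the ordinary locus is not empty.

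{\bf Proposition 5.1.} {\it We work over $k$.

(a) Let $\theta:E\to E\otimes\Omega(D)$ be an $\O$-linear map whose spectral curve is smooth and ordinary. Then $\nabla+c\,\theta$ is ordinary for all but finitely many $c\in k$.

(b) If $X$ is an ordinary curve and $\Omega(D)$ is very ample, then such a $\theta$ exists on the trivial bundle of any rank $m<p$.}

{\bf Proof.} (a) Put $\hbar=1/c$, and let $w$ be a local generator of the sheaf of vector fields vanishing on $D$. The $p$-curvature of $\nabla+c\,\theta$, multiplied by $\hbar^p$, is
$$(\hbar\nabla_w+\theta(w))^p-\hbar^{p-1}\big(\hbar\nabla_{w^p}+\theta(w^p)\big).$$
This is a polynomial in $\hbar$, equal to $\theta(w)^p$ at $\hbar=0$. So the rescaled supports form a family over the $\hbar$-line, whose fibre at zero is the Frobenius twist of the spectral curve of $\theta$. Being ordinary is an open condition.

(b) Take $\theta=\operatorname{diag}(s_1,\dots,s_m)$ with general sections $s_i$ of $\Omega(D)$. By Bertini's theorem its spectral curve is a nodal union of copies of $X$. So Frobenius is bijective on its $H^1(\O)$, and this remains true for general small perturbations. Add $\varepsilon\tilde\theta$ with $\tilde\theta$ general. Near a node joining the components $i$ and $j$, the Schur complement gives the equation
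$$(y-s_i+O(\varepsilon))(y-s_j+O(\varepsilon))=\varepsilon^2\big(\tilde\theta_{ij}\tilde\theta_{ji}+O(\varepsilon)\big).$$
As $\tilde\theta_{ij}\tilde\theta_{ji}$ does not vanish at the node, the curve is smooth for general $\varepsilon$. $\square$

\section{Two examples}

\subsection{Deformations of Euler operators}

Let $K$ be the fraction field of $W$. Consider an operator $P+Q$ with
$$P=(x\partial_x-r_1)\cdots(x\partial_x-r_m),\qquad Q\in t\,W[t][x^{\pm1},\partial_x],$$
where $r_i\in W$ and the order of $Q$ is at most $m$. Assume that
\begin{equation}\label{nonres}
r_i-r_j\bmod p\ \notin\F_p\qquad\text{for }i\neq j .
\end{equation}
The equation $(P+Q)f=0$ has formal solutions
$$x^{\mu_i(t)}u_i,\qquad u_i\in1+tK[x^{\pm1}][[t]],\qquad\mu_i(t)=r_i+\lambda_i(t),$$
with uniquely determined $\lambda_i\in tK[[t]]$; see \cite[Theorem 3.1]{KO}. When $P+Q$ is a complex family, the $e^{2\pi\sqrt{-1}\,\mu_i}$ are the eigenvalues of monodromy around the unit circle \cite[\S4]{KO}.

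{\bf Theorem 6.1.} {\it The series $\mu_i(t)$ lies in $W[[t]]$. Modulo $p^n$ it is the Taylor expansion of a function $a_\gamma$. In particular, for every $n$ it lies in the henselization of $(W/p^n)[t]$ at $(p,t)$, and so it is an algebraic power series modulo $p^n$.}

{\bf Proof.} Write $P+Q=\ell(x,t)(x\partial_x)^m+\dots$, so that $\ell=1$ modulo $t$. For large $M$, regard $x^M\ell$ as a binary form of degree $2M$. Its zero divisor $D\subset\mathbb P^1$ contains $0$ and $\infty$, and is a relative Cartier divisor over a neighbourhood $S$ of $t=0$ in $\operatorname{Spec}(W/p^n)[t]$. The cyclic module defined by $P+Q$ is a connection $E$ of rank $m$ on $U=\mathbb P^1_S\setminus D$.

At $t=0$ we have $U=\mathbb G_m$, and $E$ is the direct sum of the connections $d+r_i\,dx/x$. Its support is the union of the hyperbolas $x'y=r_i^p-r_i$, which are disjoint by (\ref{nonres}). The indicator function of the $i$-th hyperbola is a \v Cech cocycle of $j_!\A$ for the cover of $\mathbb P^1$ by the complements of $0$ and $\infty$. Let $\gamma$ be its class.

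Now work over $W[t]/(t^N)$, where again $U=\mathbb G_m$. At $t=0$ the operator $\nabla_{x\partial_x}$ acts on homomorphisms between two different summands diagonally in the basis $x^l$, $l\in\Z$. The eigenvalues $l+r_j-r_i$ are units of $W$. So the induction of Lemma 2.1, with powers of $t$ in place of powers of $p$, gives a decomposition $E=\bigoplus E_i$ into trivial line bundles with connection. Choose generators lifting the standard ones, and let $\omega_i$ be the connection forms.

Over $K$ we can write $\omega_i=(\Res_0\omega_i)\,dx/x+dh$ with $h$ divisible by $t$. The summand $E_i$ then gives a solution of the form $x^{\Res_0\omega_i}u$, with $u$ a Laurent polynomial equal to $1$ modulo $t$. Therefore
$$\mu_i=\Res_0\omega_i\in W[t]/(t^N).$$

Modulo $p^n$ this decomposition is the one from Lemma 2.1, by uniqueness. So $\tau$ sends our cocycle to the class of $\omega_i$. The trace of this \v Cech cocycle is $\pm\Res_0\omega_i$. Changing the sign of $\gamma$ if necessary, we get $a_\gamma=\mu_i$ modulo $\Lambda$ and $t^N$, for every $N$. The constant in $\Lambda$ is determined at $t=0$, so it does not depend on $N$. Finally, $a_\gamma$ is a function on an \'etale neighbourhood of the point $(p,t)$. $\square$

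{\bf Example 6.1.} The Floquet exponent of the Mathieu operator $(x\partial_x)^2-r^2+t(x+x^{-1})$ is
$$\mu(t)=r+\frac{t^2}{r(1-4r^2)}+O(t^4).$$
If $p$ is odd and $r\bmod p\notin\F_p$, then $\mu(t)$ is algebraic modulo every power of $p$.

{\bf Remark 6.1.} By Theorem 3.1, $\mu_i^p-\mu_i$ is a period of the support, for every $p$ satisfying (\ref{nonres}) and to all orders in $t$. Modulo $t^N$ with $N\le p$, this expression is $r_i^p-r_i-\lambda_i(t)$. For large $p$ this agrees with \cite[Corollary 3.1]{KO}, by which the $i$-th component of the support is the hyperbola $x'y=r_i^p-r_i-\lambda_i(t)$. Some condition such as (\ref{nonres}) is needed for integrality. In the resonant example of \cite[\S7]{KO} the computed coefficients have large powers of $p$ in their denominators.

\subsection{The first Painlev\'e equation}

The equation $q''=6q^2+t$ is the vector field
$$\xi=\partial_t+w\,\partial_q+(6q^2+t)\,\partial_w$$
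on the affine space with coordinates $q,w,t$.

{\bf Theorem 6.2.} {\it Let $p\geq5$. There is a non-empty open subset $S^{\rm ord}$ of this affine space modulo $p$ with the following property. For every $n$ there is a finite \'etale cover of its lift modulo $p^n$, with group $\Lambda\rtimes\Lambda^\times$, and a function $a_n$ on the cover such that
$$\xi(a_n)=0\quad\text{modulo }p^n,$$
and $\partial_qa_n$, $\partial_wa_n$ have no common zero. The covers form a tower, and $a_{n+1}=a_n$ modulo $p^n$.}

{\bf Proof.} The matrices of Jimbo and Miwa \cite{JM}
$$A=\begin{pmatrix}-w&x^2+qx+q^2+t/2\\4(x-q)&w\end{pmatrix},\qquad B=\begin{pmatrix}0&x/2+q\\2&0\end{pmatrix}$$
satisfy (\ref{lax}). The connection $\nabla=d-A\,dx$ has its poles in $D=4\cdot\infty$, so $g=1$ by (\ref{genus}). Let $S^{\rm ord}$ be its ordinary locus.

The spectral curve of $A\,dx$ is
$$y^2=4x^3+2tx+(w^2-4q^3-2tq).$$
Every elliptic curve has this form, so we can choose $q,w,t$ for which it is ordinary. The substitution $(x,q,w,t)\mapsto(c^2x,c^2q,c^3w,c^4t)$, followed by a diagonal conjugation, turns $\nabla$ into $d-c^5A\,dx$. By Proposition 5.1(a), $S^{\rm ord}$ is not empty.

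The leading coefficient of $A$ is nilpotent, so the $p$-curvature is nilpotent at infinity and $\bar L$ has one point there. Hence $H^1_c(L_s,\Lambda)=H^1(\bar L_s,\Lambda)$ is free of rank one. By the proof of Corollary 5.1, the pairs consisting of a generator $\gamma$ and a representative of $a_\gamma$ form a torsor under $\Lambda\rtimes\Lambda^\times$. Let $a_n$ be the tautological function on it. Theorem 4.1 gives $\xi(a_n)=0$.

By Theorems 5.1 and 5.2, it remains to show that at each point of $S^{\rm ord}$ the deformations $\partial_qA$ and $\partial_wA$ form a basis of the plane $\operatorname{im}\Theta$. Let $\delta A$ be a linear combination of them.

Put $u=1/x$ and $\tilde A=u^2A$. The matrix $\tilde A$ is cyclic over $k[u]/(u^4)$. Its trace is zero and its determinant is $-4u-2tu^3$, so neither depends on $q$ or $w$. Hence $\delta\tilde A$ is a commutator with $\tilde A$ modulo $u^4$. This means that the deformation maps to zero in $\HH^1(\mathcal C/\mathcal C^\vee)$, so it lies in $\operatorname{im}\Theta$.

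Suppose that this deformation is trivial. Then $\delta A=[Y,A]$ for a constant matrix $Y$. The coefficient of $x^2$ shows that $Y$ is a scalar plus a multiple $c\,e_{12}$ of the upper matrix unit. The upper left entry of $[Y,A]$ is then $4c(x-q)$, while that of $\delta A$ is constant. So $c=0$, hence $\delta A=0$ and the linear combination is zero. $\square$

{\bf Remark 6.2.} The field $\xi$ preserves the volume form $dq\wedge dw\wedge dt$. By Jacobi's last multiplier method, the integral $a=\lim a_n$ therefore reduces the first Painlev\'e equation to one quadrature of a closed $p$-adic analytic form.

\end{document}
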